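# Complete Graphical Criteria for Identification, Adjustment and Conditional Independence in Causal Models with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a sound and complete graphical criterion for identifying causal effects in nonparametric structural causal models with feedback cycles and latent confounders. It covers conditional effects and arbitrary collections of experiments, and it can be checked in polynomial time. It implies that the causal calculus and the generalized ID algorithm of Forré and Mooij are complete. We also characterize all adjustment sets in cyclic graphs. Finally, we show that σ-separation is complete for conditional independence, already in models with additive Gaussian noise. This proves a conjecture of Spirtes from 1995.

**Keywords:** causal effects, feedback, do-calculus, covariate adjustment, σ-separation

## 1 Introduction

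Many systems contain feedback: prices and demand respond to each other, and so do genes and their regulators. It is tempting to analyze them with the rules for acyclic graphs, but this can give wrong answers. For example, in a nonlinear model with cycles, d-separated variables need not be conditionally independent (Spirtes, 1995).

For acyclic graphs, the main graphical tools are known to be both sound and complete. This holds for d-separation (see Meek, 1995), for adjustment criteria (Shpitser et al., 2010; Perković et al., 2018), and for the do-calculus and the ID algorithm (Tian and Pearl, 2002; Huang and Valtorta, 2006; Shpitser and Pearl, 2006a). Completeness extends to conditional effects and to collections of experiments (Shpitser and Pearl, 2006b; Lee et al., 2019; Kivva et al., 2022, 2023).

For cyclic graphs, Spirtes (1995) gave a sound criterion for conditional independence and conjectured that it is complete. Forré and Mooij (2017) generalized it to σ-separation, from which they derived a sound calculus, adjustment criterion and ID algorithm (Forré and Mooij, 2019). Garcez Vicente et al. (2026) study data-driven covariate selection with cycles. To our knowledge, the converses have remained open. Mooij et al. (2020) note the lack of a completeness result for σ-separation. Ferreira and Assaad (2025) obtain results for cluster graphs that are complete relative to the calculus, and point out that the calculus itself is not known to be complete. We prove these converses; see Table 1.

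| | Acyclic graphs | Cyclic graphs, earlier work | Cyclic graphs, this paper |
|---|:-:|:-:|:-:|
| Effects from observational data | ⇔ | ⇒ | ⇔ (Theorem 5) |
| Conditional effects from several experiments | ⇔ | ⇒ | ⇔ (Theorem 5) |
| Covariate adjustment | ⇔ | ⇒ | ⇔ (Theorem 12) |
| Conditional independence | ⇔ | ⇒ | ⇔ (Theorem 13) |

*Table 1: Nonparametric results that are sound (⇒), or sound and complete (⇔).*

As an illustration, consider the graph with edges $S\rightleftarrows X\to Y$ and $S\leftrightarrow Y$. The effect of $X$ on $Y$ is identifiable in each of its acyclic subgraphs. Our criterion shows that no method identifies it from observational data in the full graph, and that an experiment on $S$ suffices.

Our adjustment criterion follows Perković et al. (2018), and our counterexamples have parallels in their work. They show that an edge which is not *visible* can conceal a confounder. They also refute invalid adjustment sets by a model supported on a few paths, in which the bias is a product of nonzero factors. We show that every directed cycle can conceal a confounder, even when all noise variables are private to their nodes (Lemma 8). Effects can then be computed as products along chains of cycles and paths.

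That the Jacobian of a cycle creates dependence was observed by Spirtes (1995), and parity counterexamples go back to the acyclic completeness proofs. The new step is to make the Jacobian correlate hidden signs that are independent of the values passed around the cycle, under all interventions at once.

Our identification and adjustment results are nonparametric: the state spaces and mechanisms are unrestricted. More effects may be identifiable in subclasses such as linear or discrete models. We do not consider selection bias.

## 2 Preliminaries

The published results that we use are stated in Appendix A.

**Graphs.** A *directed mixed graph* $\mathcal G$ has a finite node set $V$, and directed ($\to$) and bidirected ($\leftrightarrow$) edges between distinct nodes. Directed cycles, including those of length two, are allowed. The subgraph induced by $A\subseteq V$ is $\mathcal G_A$.

**Ancestral relationships.** We write $\operatorname{Pa}(B)$ and $\operatorname{An}(B)$ for the parents and ancestors of $B$ in $\mathcal G$, and $\operatorname{An}(B,\mathcal G_A)$ for its ancestors in $\mathcal G_A$. Every node is its own ancestor and descendant. Let $\operatorname{Fa}(B)=B\cup\operatorname{Pa}(B)$. A set $B$ is *ancestral* in $\mathcal G_A$ if $\operatorname{An}(B,\mathcal G_A)=B$. The *strong component* $\operatorname{Sc}(v)$ consists of the nodes that are both ancestors and descendants of $v$.

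**Links and districts.** A *link* is the node set of a bidirected edge or of a directed cycle. A nonempty set $F$ is *linked* if, for every nonempty $S\subsetneq F$, some link contained in $F$ meets both $S$ and $F\setminus S$. Singletons and strong components are linked, and so is the union of two intersecting linked sets. The maximal linked subsets of $A$ partition $A$. We call them the *districts* of $\mathcal G_A$; they are the consolidated districts of Forré and Mooij (2019).

**σ-separation.** Walks may repeat nodes, and paths may not. An inner node $v$ of a walk is a *collider* if both adjacent edges have an arrowhead at $v$. It is *blockable* if one of these edges is $v\to w$ with $w\notin\operatorname{Sc}(v)$. A path with endpoints outside $Z$ is *open* given $Z$ if all its colliders are in $\operatorname{An}(Z)$ and none of its blockable nodes is in $Z$. Two sets are *σ-separated* given $Z$ if no open path joins them.

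**Models.** A structural causal model on $\mathcal G$ consists of measurable equations
$$\xi_v=h_v(\xi_{\operatorname{Pa}(v)},\varepsilon_v),\qquad v\in V,$$
on standard Borel spaces. Each $\varepsilon_v$ is a subvector of a finite family $\varepsilon$ of independent noise variables. Distinct nodes may share a noise variable only if a bidirected edge joins them.

The system is *simple* (cf. Bongers et al., 2021) if, for every $A\subseteq V$ and all values of $(\xi_{V\setminus A},\varepsilon)$, the equations of $A$ have a unique solution, measurable in these values. The law of this solution is the distribution of $\xi_A$ under $do(\xi_{V\setminus A})$.

By a *model* we mean a simple system in which these laws have strictly positive, jointly measurable densities
$$q_A(\xi)=f(\xi_A\mid do(\xi_{V\setminus A}))$$
with respect to products $\mu_A$ of σ-finite measures $\mu_v$. Marginals and conditionals of $q_A$ are written $f_A(B\mid W)$. Equalities of densities hold almost everywhere. We abbreviate $\xi_X,\xi_Y,\xi_Z$ by $x,y,z$.

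## 3 The Identification Criterion

Let $X,Y,Z$ be pairwise disjoint node sets with $Y\ne\emptyset$. The data consist of the densities $q_A$ for $A$ in a family $\mathcal A$ of subsets of $V$. Thus $A$ stands for the experiment that intervenes on $V\setminus A$, and $\mathcal A=\{V\}$ means observational data.

**Definition 1 (Identifiability).** The effect $f(y\mid do(x),z)$ is *identifiable* from $\mathcal A$ in $\mathcal G$ if it coincides in any two models on $\mathcal G$ that have the same state spaces, reference measures and densities $q_A$, $A\in\mathcal A$.

Only some districts matter for a conditional effect. The following reduction adapts that of Tian (2004).

**Definition 2 (Relevant districts).** Let $D=\operatorname{An}(Y\cup Z,\mathcal G_{V\setminus X})$. For a district $C$ of $\mathcal G_D$, let $N(C)=\operatorname{Fa}(C)\setminus(X\cup Z)$. Then $C$ is *relevant* if there are districts $C=C_1,\dots,C_n$ of $\mathcal G_D$, $n\geq1$, such that $N(C_i)$ meets $N(C_{i+1})$ for all $i<n$, and $N(C_n)$ meets $Y$.

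If $Z=\emptyset$, then every district of $\mathcal G_D$ is relevant.

**Definition 3 (Hull).** A linked set $F$ is *rooted* in a nonempty set $O\subseteq F$ if $\operatorname{An}(O,\mathcal G_F)=F$. For a linked set $C\subseteq A$, $\operatorname{Hull}(C,A)$ is the union of all subsets of $A$ that are rooted in $C$.

A set $F\neq C$ rooted in $C$ is the cyclic analogue of a hedge (Shpitser and Pearl, 2006a). Unions of sets rooted in $C$ are rooted in $C$. Hence one maximal set decides whether a hedge exists, much as the constructive set of Perković et al. (2018) decides whether an adjustment set exists.

To compute the hull, start from $F=A$ and alternate the steps
$$F\leftarrow\operatorname{An}(C,\mathcal G_F),\qquad F\leftarrow\text{the district of }\mathcal G_F\text{ containing }C. \tag{1}$$
Both steps retain every subset rooted in $C$, and a set fixed by both is rooted in $C$. So the hull is reached in at most $|A|$ rounds, each of which takes linear time.

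**Definition 4 (Identification criterion).** The *identification criterion* holds if, for every relevant district $C$, there is an $A\in\mathcal A$ with $C\subseteq A$ and $\operatorname{Hull}(C,A)=C$.

**Theorem 5.** *In every directed mixed graph, $f(y\mid do(x),z)$ is identifiable from $\mathcal A$ if and only if the identification criterion holds. In that case,*
$$f(y\mid do(x),z)=\frac{\int\prod_C q_C\,d\mu_{K\setminus Y}}{\int\prod_C q_C\,d\mu_K},\qquad K=\bigcup_C N(C), \tag{2}$$
*where $C$ ranges over the relevant districts, and each $q_C$ is obtained from the data along the steps (1).*

Our derivation of (2) uses only the causal calculus and the rules of probability. Moreover, for $Z=\emptyset$ and $\mathcal A=\{V\}$, the steps (1) are those of the generalized ID algorithm of Forré and Mooij (2019), which fails exactly when they stop at a set larger than $C$. This gives the following result.

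**Corollary 6.** *Every effect that is identifiable in the sense of Definition 1 can be derived with the causal calculus based on σ-separation. If the generalized ID algorithm fails, then the effect is not identifiable from observational data.*

### 3.1 Examples

**Example 1.** In the graph from the introduction, the only relevant district for $f(y\mid do(x))$ is $\{Y\}$. The set $\{S,X,Y\}$ is linked through $\{S,X\}$ and $\{S,Y\}$, and it is rooted in $\{Y\}$. So the effect is not identifiable from observational data. For $A=\{X,Y\}$ the hull is $\{Y\}$, and we obtain $f(y\mid do(x))=f(y\mid x,do(s))$.

**Example 2.** Take the edges $X\to M_1\rightleftarrows M_2\to Y$ and $X\leftrightarrow Y$. The relevant districts $\{M_1,M_2\}$ and $\{Y\}$ equal their hulls in $V$, so $f(y\mid do(x))$ is identifiable from observational data. Adding $Y\to M_2$ merges the two districts. The hull then contains $X$, and identifiability is lost.

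### 3.2 Proof of Theorem 5

The proof rests on three lemmas, which are proved in Appendix B. The first is the district factorization of Tian and Pearl (2002), in the cyclic form of Forré and Mooij (2019). We derive it from the calculus because Corollary 6 requires this.

**Lemma 7.** *The following statements are consequences of the causal calculus.*

1. *If $B$ is ancestral in $\mathcal G_A$, then $q_B=\int q_A\,d\mu_{A\setminus B}$. For every $B$, the density $q_B$ depends only on $\xi_{\operatorname{Fa}(B)}$.*
2. *Let $S_1,\dots,S_n$ be the strong components of $\mathcal G_A$ in topological order, and let $A_i=S_1\cup\dots\cup S_i$. For every district $B$ of $\mathcal G_A$,*
$$q_B=\prod_{i:\,S_i\subseteq B}f_A(S_i\mid A_{i-1}).$$
*In particular, $q_A=\prod_Bq_B$.*

The second lemma says that a linked set can act as if it had one hidden common cause. An *angle* is a variable with values in $\mathbb R/2\pi\mathbb Z$.

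**Lemma 8 (Hidden parity).** *Let $F$ be linked. There are a simple system on $\mathcal G$ whose nodes carry vectors of angles, signs $W_v\in\{\pm1\}$ for $v\in F$, and a constant $\rho\ne0$ with the following properties. Each $W_v$ is a function of $(\xi_{\operatorname{Pa}(v)},\varepsilon_v)$, and under every intervention $do(\xi_{V\setminus A})$:*

1. *the angles at the nodes of $A$ are jointly uniform and independent of $(W_v)_{v\in F\cap A}$;*
2. *for nonempty $S\subseteq F\cap A$, the mean of $\prod_{v\in S}W_v$ is $\rho$ if $S=F$, and $0$ otherwise.*

The third lemma builds models whose interventional densities are all prescribed.

**Definition 9 (Gates).** A *bit* is a $\pm1$-valued variable attached to a node. A *gate* $k$ has one *output* bit at each node of a nonempty set $O_k$. We write $\beta_k$ for the product of its outputs. The gate also has finitely many *terms* $\tau$, each consisting of

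- a set $F_\tau$ rooted in $O_k$,
- a real coefficient $a_\tau$, equal to $1$ unless stated otherwise, and
- a product $\chi_\tau$ of *input* bits attached to nodes in $\operatorname{Fa}(F_\tau)$.

A finite list of gates is *admissible* if no bit is an output of two gates, and no input of a gate is an output of that gate or a later one. A *copy gate* along $u\to v$ has one output at $v$ and one term, with $F_\tau=\{v\}$ and one input at $u$.

**Lemma 10.** *For every admissible list of gates there are $\delta>0$ and state spaces, consisting of the given bits and of further bits and angles, with the following property. For all numbers $t_k$ with $|t_k|\le\delta$, some model on $\mathcal G$ satisfies*
$$q_A=\prod_k\Bigl(1+t_k\beta_k\sum_{\tau\in k:\;F_\tau\subseteq A}a_\tau\chi_\tau\Bigr)\qquad\text{for all }A\subseteq V, \tag{3}$$
*with respect to the uniform probability measures.*

**Proof of Theorem 5.** Suppose first that the criterion holds. By Lemma 7, each step of (1) expresses the new density $q_F$ through the previous one. Hence the data determine $q_C$ for every relevant $C$.

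Since $D$ is ancestral in $\mathcal G_{V\setminus X}$, the density $f(\xi_D\mid do(x))$ equals $q_D$. This is the product of $q_C$ over all districts of $\mathcal G_D$. The relevant factors depend only on $\xi_{K\cup X\cup Z}$, the other factors do not depend on $\xi_K$, and $Y\subseteq K\subseteq D\setminus Z$. The integral of the other factors over $D\setminus(K\cup Z)$ therefore cancels when we condition on $z$. This proves (2).

Now suppose that a relevant district $C$ violates the criterion. Let $H_1,\dots,H_m$, $m\ge0$, be the sets $\operatorname{Hull}(C,A)$ for those $A\in\mathcal A$ that contain $C$. Each $H_j$ strictly contains $C$. Each $H_j$ also meets $X$. Otherwise it would be a linked subset of $D$, contradicting the maximality of $C$.

Take $C=C_1,\dots,C_n$ as in Definition 2. Choose $w_i\in N(C_i)\cap N(C_{i+1})$ for $i<n$, and $w_n\in N(C_n)\cap Y$. Attach a new bit $\ell_i$ to each $w_i$. We use the following gates, all with new output bits.

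1. Gate 1 has outputs at $C$. For each $J\subseteq\{1,\dots,m\}$ it has a term with set $C\cup\bigcup_{j\in J}H_j$, coefficient $(-1)^{|J|}$ and input $\ell_1$.
2. Gate $i$, for $2\le i\le n$, has outputs at $C_i$ and one term, with set $C_i$ and inputs $\ell_{i-1},\ell_i$.
3. For each output of these gates, take a shortest directed path in $\mathcal G_D$ from its node to $Y\cup Z$, possibly of length zero. Pass the bit along this path by copy gates. Call the last bit on the path *terminal*.

This list is admissible. Let $r$ be its length. Apply Lemma 10 with $t_1=t\in\{0,\delta\}$ and $t_k=\delta$ for $k>1$. The factor of gate 1 in $q_A$ is
$$1+t\,\beta_1\ell_1\,\mathbf 1[C\subseteq A]\prod_{j=1}^m\bigl(1-\mathbf 1[H_j\subseteq A]\bigr).$$
It equals $1$ for every $A\in\mathcal A$, so the two models give the same data.

For $A=V\setminus X$ this factor is $1+t\beta_1\ell_1$, and the terms of all other gates are present. Thus $q_{V\setminus X}=\prod_k(1+t_k\pi_k)$, where $\pi_k$ is the product of the inputs and outputs of gate $k$.

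The bit $\ell_n$ and the terminal bits occur in exactly one $\pi_k$ each. Every other bit in this product occurs in exactly two, and is attached to a node outside $X\cup Z$. These shared bits connect all the gates. Hence, when we expand the product and average over the shared bits, only the empty and the full product survive. The result is
$$1+t\,\delta^{r-1}\gamma_Y\gamma_Z.$$
Here $\gamma_Y$ is $\ell_n$ times the terminal bits at $Y$, and $\gamma_Z$ is the product of the terminal bits at $Z$. Therefore
$$E[\gamma_Y\mid do(x),z]=t\,\delta^{r-1}\gamma_Z.$$
The two models disagree at every $(x,z)$, so the effect is not identifiable. $\square$

The two models can be made to use every edge of $\mathcal G$, by taking their products with one fixed model that does. They can also be made real-valued. To do so, add a uniform angle to each node and apply a measure-preserving Borel bijection onto $[0,1]$ (Kechris, 1995, Theorem 17.41).

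## 4 Covariate Adjustment

Let $X\neq\emptyset$. We call $Z$ an *adjustment set* relative to $(X,Y)$ if every model on $\mathcal G$ satisfies
$$f(y\mid do(x))=\int f(y\mid x,z)f(z)\,d\mu_Z. \tag{4}$$
A path from $X$ to $Y$ is *proper* if it meets $X$ only in its first node. It is *causal* if all its edges are directed towards $Y$, and *non-causal* otherwise.

**Definition 11 (Forbidden set; cf. Perković et al., 2018).** The set $\operatorname{Forb}$ consists of all descendants of nodes outside $X$ that lie on proper causal paths from $X$ to $Y$.

**Theorem 12.** *In every directed mixed graph, $Z$ is an adjustment set relative to $(X,Y)$ if and only if both of the following hold:*

- **(Forbidden set)** $Z\cap\operatorname{Forb}=\emptyset$;
- **(Blocking)** *no proper non-causal path from $X$ to $Y$ is open given $Z$.*

For acyclic graphs this is the known adjustment criterion. The proof is in Appendix C.

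**Example 3.** Take the edges $X\to Y$ and $X\leftrightarrow Z_1\rightleftarrows Z_2\leftrightarrow Y$. Both non-causal paths contain a collider, so the empty set is an adjustment set. The set $\{Z_1,Z_2\}$ blocks both paths in the sense of d-separation. However, neither node is blockable on these paths, so $\{Z_1,Z_2\}$ is not an adjustment set.

## 5 Completeness of σ-Separation

Spirtes (1995) considers directed graphs and *pseudo-indeterministic* models. In these, the errors are independent, densities and the Jacobian exist, each variable is a function of the errors of its ancestors, and each error is a function of its variable and that variable's parents. The models of Lemma 10 violate the last condition, so we need a different construction.

For a graph without bidirected edges, consider the equations
$$\xi_v=\sum_{w\in\operatorname{Pa}(v)}b_{vw}\xi_w-\sum_{\substack{T\subseteq\operatorname{Pa}(v)\\1\le|T|\le2}}c_{vT}\cos\Bigl(\sum_{w\in T}\xi_w\Bigr)+\varepsilon_v, \tag{5}$$
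with independent $\varepsilon_v\sim\mathcal N(0,\omega_v)$. Let $\Omega$ be the open convex set of parameters such that $\omega_v>0$ and $\sum_w|b_{vw}|+2\sum_T|c_{vT}|<1$ for all $v$. On $\Omega$ the right-hand side is a contraction in the maximum norm. Hence (5) defines a model, and this model is pseudo-indeterministic.

**Theorem 13.** *For Lebesgue-almost every parameter in $\Omega$, the following holds for all pairwise disjoint $X,Y,Z$. The variables $\xi_X$ and $\xi_Y$ are independent given $\xi_Z$ if and only if $X$ and $Y$ are σ-separated given $Z$.*

The proof is in Appendix D. Replacing each bidirected edge by a latent common parent preserves σ-separation. So every directed mixed graph has a real-valued model whose conditional independencies are exactly its σ-separations.

Spirtes' *collapsed graph* replaces the edges within each strong component by a complete acyclic graph. It also makes each outside parent of the component a parent of all its nodes. By Fact 17, Theorem 13 gives the following.

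**Corollary 14 (Spirtes' conjecture).** *If a conditional independence holds in all pseudo-indeterministic models of a directed graph, then the corresponding d-separation holds in its collapsed graph.*

## 6 Discussion

The sound methods for cyclic graphs treat the nodes of a cycle as if they were confounded. We have shown that this loses nothing in nonparametric models, whether the aim is identification, adjustment or reading off conditional independence. Theorem 13 also shows that σ-faithfulness, an assumption of causal discovery with cycles (Mooij and Claassen, 2020), can be met in every graph.

The counterexamples for Theorems 5 and 12 use either several coordinates per node or mechanisms that are only measurable. We do not know whether these two criteria remain necessary for scalar variables with smooth mechanisms. Selection bias and systems with several equilibria are further directions for future work.

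# Appendix

## A Preliminaries

The solution maps of a simple system satisfy the compatibility conditions of Forré and Mooij (2019), so their results apply.

**Fact 15 (Markov property; Forré and Mooij, 2017, and 2019, Theorem 5.2).** In a simple system, σ-separation implies conditional independence.

**Fact 16 (Causal calculus; Forré and Mooij, 2019, Theorem 7.2).** Let $\mathcal G_A^+$ be $\mathcal G_A$ with a new node $I_v$ and an edge $I_v\to v$ for each $v\in A$. Write $\perp$ for σ-separation in $\mathcal G_A^+$. For pairwise disjoint $B,C,W\subseteq A$, every model satisfies:

- **Rule 1.** If $B\perp C\mid W$, then $f_A(B\mid C\cup W)=f_A(B\mid W)$.
- **Rule 2.** If $B\perp I_C\mid C\cup W$, then $f_{A\setminus C}(B\mid W)=f_A(B\mid C\cup W)$.
- **Rule 3.** If $B\perp I_C\mid W$, then $f_{A\setminus C}(B\mid W)=f_A(B\mid W)$.

The nodes of $V\setminus A$ are omitted because they are held fixed and block every path through them.

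**Fact 17 (Forré and Mooij, 2017; Mooij and Claassen, 2020).** σ-separation in a directed graph is equivalent to d-separation in any of its acyclifications, and in particular in its collapsed graph.

**Fact 18 (Spirtes, 1995, Theorem 3).** In a directed graph, let $u,u'\notin Z$ be distinct nodes. Join two nodes outside $Z$ if both lie in $\operatorname{Fa}(v)$ for some $v\in\operatorname{An}(\{u,u'\}\cup Z)$. If this connects $u$ to $u'$, then their partial covariance given $Z$ does not vanish identically over the linear models on the graph with independent errors.

We also use the following observation.

**Lemma 19.** *In a directed graph, take a walk with no endpoint and no blockable node in $Z$. Cut it into pieces at all occurrences of nodes outside $Z$. For each piece, one strong component $S$ contains its inner nodes and the heads of all its edges. Its endpoints lie in $\operatorname{Fa}(S)$.*

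**Proof.** This is clear for a single edge. An inner node $v$ of a piece lies in $Z$ and so is not blockable. Hence both adjacent edges have their heads in $\operatorname{Sc}(v)$. Consecutive inner nodes share an edge, so their strong components coincide. $\square$

## B Proofs for Section 3

**Proof of Lemma 7.** (1) A path from $I_{A\setminus B}$ to $B$ without colliders would be directed. This is impossible because $B$ is ancestral. Rule 3 with $W=\emptyset$ gives the first claim. The second follows by taking $A=B\cup(V\setminus\operatorname{Fa}(B))$.

(2) Fix $S_i\subseteq B$. The set $A_i$ is ancestral in $\mathcal G_A$, and $B\cap A_i$ is ancestral in $\mathcal G_B$. By part (1) and the chain rule, it suffices to show that
$$f_{A_i}(S_i\mid A_{i-1})=f_{B\cap A_i}(S_i\mid B\cap A_{i-1}).$$
This is Rule 2, provided that $S_i\perp I_{A_i\setminus B}\mid A_{i-1}$ in $\mathcal G^+_{A_i}$.

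Suppose that an open path leads from some $I_c$, $c\in A_i\setminus B$, to $S_i$. Stop it at its first node in $S_i$. Its inner nodes then lie in $A_{i-1}$, so none is blockable.

Label each edge by the district of $\mathcal G_A$ that contains its arrowheads. This is well defined, because the ends of a bidirected edge share a district. Both edges at an inner node are labeled by the district of that node, so all labels agree. The first label is not $B$, since $c\notin B$. The last label is $B$, since no edge is directed from $S_i$ to $A_{i-1}$. This is a contradiction. $\square$

**Proof of Lemma 8.** We first treat a single link. For a bidirected edge, give both ends the same fair sign. Both properties then hold with $\rho=1$.

For a cycle $v_1\to\dots\to v_n\to v_1$, give $v_i$ two private uniform noise angles $U_i,\Phi_i$ and the equation
$$\Theta_i=U_i+\tfrac12\sin(\Theta_{i-1}+\Phi_i),$$
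with indices modulo $n$. Put $\Psi_i=\Theta_{i-1}+\Phi_i$. Let $T_i=1$ if $\cos\Psi_i\ge0$, and $T_i=-1$ otherwise.

Fix an intervention, and let $I=\{i:v_i\in A\}$. Write $\Theta_i=U_i+s_i$ for $i\in I$. The equations become a fixed point problem for a contraction of $[-\frac12,\frac12]^I$. So they have a unique solution, which is measurable, and the system is simple.

For fixed $\Phi_I$, the map $\Theta_I\mapsto U_I$ is thus a smooth bijection of the torus. If the cycle is not contained in $A$, its Jacobian matrix is unit triangular after reordering. Otherwise its determinant is $1-2^{-n}\prod_i\cos\Psi_i>0$. For fixed $\Theta_I$, the map $\Phi_I\mapsto\Psi_I$ is a translation. Hence $(\Theta_I,\Psi_I)$ has density
$$1-\mathbf 1[\,|I|=n\,]\;2^{-n}\prod_{i\in I}\cos\psi_i \tag{6}$$
with respect to the uniform law.

The density (6) does not involve $\Theta_I$. So $\Theta_I$ is uniform and independent of $T_I$. Under the uniform law, $T_i$ and $\cos\Psi_i$ have mean $0$, and their product has mean $2/\pi$. By (6), the product of the $T_i$ over a nonempty subset of $I$ that is not the whole cycle has mean $0$. Over the whole cycle it has mean $-\pi^{-n}$.

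For general $F$, run an independent copy of these constructions for each link $e\subseteq F$, with signs $T_{e,v}$. Put $W_v=\prod_{e\ni v}T_{e,v}$. The first property is inherited from the copies, and
$$E\prod_{v\in S}W_v=\prod_eE\prod_{v\in S\cap e}T_{e,v}.$$
If $\emptyset\ne S\subsetneq F$, then some link meets $S$ without being contained in it, and its factor vanishes. If $S=F$, then every factor is a nonzero constant. For a singleton $F$ the products are empty, and $\rho=1$. $\square$

**Proof of Lemma 10.** For each term $\tau$ of each gate $k$, take an independent copy of the system of Lemma 8 for $F_\tau$, with signs $W_{\tau,v}$ and constant $\rho_\tau$.

Attach an auxiliary bit $c_{\tau,u}$ to each $u\in F_\tau\setminus O_k$. Assign it to a child of $u$ in $F_\tau$ whose directed distance to $O_k$ in $\mathcal G_{F_\tau}$ is smaller. Assign each input of $\tau$ to one node of $F_\tau$ that is either its own node or a child of its own node. Let $m_{\tau,v}$ be $W_{\tau,v}$ times all bits assigned to $v$ for the term $\tau$.

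The equations for the bits are as follows.

- A bit that is neither auxiliary nor an output is a private fair sign.
- Each auxiliary bit satisfies $c_{\tau,v}=m_{\tau,v}$.
- The output $b_{k,v}$ at $v\in O_k$ is drawn with private noise so that its mean is $\sum_{\tau\in k}\alpha_{\tau,v}m_{\tau,v}$.

To define the weights, let $n_k$ be the number of terms of gate $k$. At one fixed node of $O_k$, put $\alpha_{\tau,v}=t_ka_\tau n_k^{|O_k|-1}/\rho_\tau$. At the other nodes, put $\alpha_{\tau,v}=1/n_k$. For small $\delta$ all means lie in $[-1,1]$, and
$$\rho_\tau\prod_{v\in O_k}\alpha_{\tau,v}=t_ka_\tau. \tag{7}$$

Order the bits by listing the fair signs first and then proceeding gate by gate. Within a gate, list the auxiliary bits by decreasing distance, and then the outputs. A bit at $v$ depends only on the noise of $v$, the angles at its parents, and earlier bits at $v$ or its parents. Substituting for the earlier bits at $v$ gives equivalent structural equations on $\mathcal G$. Under any intervention the angles are uniquely determined, and the bits then follow in order. So the system is simple.

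Fix $A$. Given the angles and the signs $W_{\tau,v}$, the bits at $A$ have density $\prod_kR_k$, where
$$R_k=\prod_{v\in O_k\cap A}\Bigl(1+b_{k,v}\sum_{\tau\in k}\alpha_{\tau,v}m_{\tau,v}\Bigr)\prod_{\tau\in k}\ \prod_{v\in(F_\tau\setminus O_k)\cap A}(1+c_{\tau,v}m_{\tau,v}).$$
The angles are uniform and independent of the signs, and different terms have independent signs. Hence $q_A=\prod_kE[R_k]$, where the mean is taken over the signs with the bits held fixed.

Expand $R_k$. Each summand contains $m_{\tau,v}$ for $v$ in some set $S_\tau\subseteq F_\tau\cap A$, and the sets $S_\tau\cap O_k$ are pairwise disjoint. By Lemma 8, its mean vanishes unless every $S_\tau$ is either empty or equal to $F_\tau$. Since every $F_\tau$ contains $O_k$, at most one $S_\tau$ is then nonempty.

The summand with $S_\tau=F_\tau$ occurs exactly when $F_\tau\subseteq A$. In it, each auxiliary bit of $\tau$ appears twice and cancels. By (7), its mean is $t_ka_\tau\beta_k\chi_\tau$. This proves (3). The densities are positive once $\delta$ is small enough. $\square$

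## C Proofs for Section 4

**Proof of Theorem 12 (soundness).** Assume both conditions. We first show that $X\cap\operatorname{Forb}=\emptyset$. Otherwise some proper causal path $p$ has a non-initial node that is an ancestor of $X$. Take a shortest directed path from the non-initial nodes of $p$ to $X$. Traverse it backwards and continue along $p$. This gives a proper non-causal path without colliders whose inner nodes lie in $\operatorname{Forb}$. That path is open, a contradiction.

Let $D=\operatorname{An}(Y,\mathcal G_{V\setminus X})$ and $B=D\cap\operatorname{Forb}$. Every node of $B$ has a directed path to $Y$ within $B$. Every descendant of $X$ in $D$ lies in $B$. Indeed, take a directed path to it that meets $X$ only at the start. The second node of this path is in $D$, and so lies on a proper causal path.

Let $P$ consist of the nodes in $(Y\cup\operatorname{Pa}(B))\setminus(B\cup X)$, together with the noise variables in the equations of $B$. (Similar parent sets are used by Henckel et al., 2022.) The nodes in $P$ lie in $D\setminus B$, so they are not descendants of $X$. Hence the value $\xi_P$ is unchanged by $do(x)$. Solving the equations of $B$ gives a measurable map $g$ such that $\xi_Y=g(\xi_X,\xi_P)$ without intervention, and $\xi_Y=g(x,\xi_P)$ under $do(x)$.

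Now drop the bidirected edges and draw the noise variables as nodes. Suppose that in this graph an open path leads from $X$ to some $w\in P\setminus Z$. We may take it to be proper. All its nodes are ancestors of $X\cup Z\cup\{w\}$. This set avoids $\operatorname{Forb}$, which is closed under taking descendants. So the path avoids $\operatorname{Forb}$.

If $w\notin Y$, extend the path by an edge into $B$ and then by a directed path within $B$ to $Y$. Replace its noise nodes by bidirected edges. We obtain an open proper path from $X$ to $Y$ in $\mathcal G$. It is non-causal, because it contains a bidirected edge or a non-descendant of $X$. This contradicts the blocking condition.

By Fact 15, $\xi_P$ is therefore independent of $\xi_X$ given $\xi_Z$. By positivity, $f(\cdot\mid x,z)$ is the density of $g(x,\xi_P)$ given $\xi_Z=z$, for almost all $(x,z)$. Integrating against $f(z)$ gives (4). $\square$

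**Proof of Theorem 12 (completeness).** Replace each bidirected edge by a new parentless node with two children. This preserves both conditions. A model on the new graph gives a model on $\mathcal G$ when the new nodes are regarded as noise. So we may assume that all edges are directed. We apply Lemma 10 with all $t_k$ equal to a small $t\in(0,1)$.

Suppose first that a proper causal path $w_0\to\dots\to w_n$ meets $Z$, and let $w_j$ be its last node in $Z$. Attach bits $\ell_0,\dots,\ell_n$ to its nodes and join them by copy gates. Then $E[\ell_n\mid do(x)]=t^n\ell_0$. In contrast, $E[\ell_n\mid x,z]=t^{n-j}\ell_j$, which has mean zero under $f(z)$. So (4) fails.

Now suppose that no proper causal path meets $Z$, but that one of the conditions fails. A *detour* at a node of $\operatorname{An}(Z)\setminus Z$ follows a shortest directed path to $Z$ and returns along it. If the blocking condition fails, take an offending path and insert a detour at each collider outside $Z$. Otherwise, take a proper causal path with a non-initial node in $\operatorname{An}(Z)$, and insert a detour there.

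Discard the part of the walk before its last visit to $X$. If anything is discarded, this visit is on the return leg of a detour, so the remaining walk starts with an edge into $X$. In all cases we obtain a walk from $X$ to $Y$ such that

- it visits $X$ only at its start, and some edge points backwards;
- all its colliders, and none of its blockable nodes, are in $Z$.

Let $w_0,\dots,w_n$ be the successive occurrences of nodes outside $Z$, and attach a new bit $\ell_i$ to each $w_i$. If the piece from $w_{i-1}$ to $w_i$ is a single edge, join $\ell_{i-1}$ and $\ell_i$ by a copy gate along that edge. Otherwise call the piece *long*, and take its strong component $S_i$ from Lemma 19. Use a gate with one output $b_i$ at an inner node, and one term with set $S_i$ and inputs $\ell_{i-1},\ell_i$.

If there are long pieces, let $j$ be the index of the last one. Give its gate a second term, with set $S_j$ and the single input $\ell_{j-1}$. No $w_i$ is a collider, so no bit is an output twice. The copy gates orient edges of the line $0,\dots,n$, so the gates can be listed admissibly.

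If there is no long piece, then the walk has no collider, and its first edge points into $w_0$. The corresponding gate is absent under $do(x)$. So $E[\ell_n\mid do(x)]=0$, whereas $E[\ell_n\mid x,z]=t^n\ell_0$. Hence (4) fails.

Otherwise put $s=\ell_0\prod_ib_i$. Averaging $q_V$ over $\ell_1,\dots,\ell_{n-1}$ gives $1+t^js+t^ns\ell_n$. Hence $f(z)=1$, and
$$\int E[\ell_n\mid x,z]f(z)\,d\mu_Z=\frac12\sum_{s=\pm1}\frac{t^ns}{1+t^js}=-\frac{t^{n+j}}{1-t^{2j}}\ne0.$$
Under $do(x)$, averaging over the $b_i$ removes the factors of all long pieces. The remaining factors are invariant under flipping $\ell_j,\dots,\ell_n$ together. So $E[\ell_n\mid do(x)]=0$, and (4) fails again. $\square$

## D Proofs for Section 5

**Proof of Theorem 13.** One direction is Fact 15. For the other, let nodes $u,u'$ be joined by a path that is open given $Z$. There are finitely many such triples, so it suffices to show that $\xi_u$ and $\xi_{u'}$ are dependent given $\xi_Z$ for almost all parameters.

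*Reduction to one parameter value.* Let $A=\operatorname{An}(\{u,u'\}\cup Z)$, and write (5) as $\xi_v=g_v(\xi)+\varepsilon_v$. Let $J=(\partial g_v/\partial\xi_w)_{v,w\in A}$, and let $\phi_v$ be the density of $\varepsilon_v$. Then $\xi_A$ has density
$$p(\xi)=\det(I-J(\xi))\prod_{v\in A}\phi_v(\xi_v-g_v(\xi)).$$
With the column vectors $e_v=(1,\sin\xi_v)^{\mathsf T}$, define the $2\times2$ matrix
$$\Gamma=\int e_ue_{u'}^{\mathsf T}\;p(\xi)\big|_{\xi_Z=0}\;d\xi_{A\setminus Z}.$$

The cosine terms and $J$ are bounded, and the linear part of $\xi-g(\xi)$ is invertible. So $p$ has a Gaussian bound, uniformly over complex parameters near any point of $\Omega$. Hence $\det\Gamma$ is real analytic on $\Omega$, and the integral is continuous in the value assigned to $\xi_Z$.

Conditional independence would make the integral singular for almost every value of $\xi_Z$, and hence for the value $0$. Since $\Omega$ is connected, it suffices to find one parameter with $\det\Gamma\ne0$.

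*A chain of blocks.* Join two nodes of $A\setminus Z$ if both lie in $\operatorname{Fa}(v)$ for some $v\in A$. Call the connected components *blocks*. The open path lies in $A$. By Lemma 19, there are blocks $K_0\ni u,\dots,K_n\ni u'$ and strong components $S_1,\dots,S_n\subseteq A$ such that $\operatorname{Fa}(S_i)$ meets both $K_{i-1}$ and $K_i$.

Take $n\ge0$ minimal. Then the blocks are distinct, and so are the components. Since $\operatorname{Fa}(S_i)$ meets two blocks, $|S_i|\ge2$.

Suppose that a block $K$ meets $\operatorname{Fa}(S_i)$. We claim that there are an edge $w\to v$ in $S_i$ and a node $a\in K\cap\operatorname{Pa}(v)$ such that
$$w=a,\qquad\text{or}\qquad w\in Z\text{ and }a\notin S_i. \tag{8}$$
If $K$ meets $S_i$, take $a=w\in K\cap S_i$ and any child $v\in S_i$. Otherwise take $a\in K$ with a child $v\in S_i$, and a parent $w\in S_i$ of $v$. Then $w\in Z$, since $w$ would otherwise belong to $K$.

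Applying the claim to $K_{i-1}$ gives an edge $w_i\to v_i$ and a node $u'_{i-1}\in K_{i-1}$. Applying it to $K_i$ gives an edge $w_i'\to v_i'$ and a node $u_i\in K_i$. Here $v_i\ne v_i'$, because the blocks differ. Put $u_0=u$ and $u_n'=u'$.

*The linear coefficients.* Suppose that $v\in A$ and that $\operatorname{Fa}(v)$ meets $K_i$. If $v\notin\operatorname{An}(Z)$, then $v\in K_i$, and $v$ has a directed path to $u$ or $u'$ that avoids $Z$. The end of this path lies in $K_i$, so it is $u_i$ or $u_i'$. In either case, $v\in\operatorname{An}(\{u_i,u_i'\}\cup Z)$.

Set $c=0$ for the moment. By Fact 18, the covariance $\kappa_i$ of $\xi_{u_i}$ and $\xi_{u_i'}$ given $\xi_Z$ is a nonzero rational function of $(b,\omega)$. If $u_i=u_i'$, it is a positive variance. We can therefore fix small positive coefficients $b$ and variances $\omega$ such that all $\kappa_i\ne0$.

*The nonlinear coefficients.* For $i=1,\dots,n$, set
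$$c_{v_i,\{u'_{i-1},w_i\}}=c_{v_i',\{u_i,w_i'\}}=\eta,$$
and let all other $c_{vT}$ be zero. At $\xi_Z=0$, each factor $\phi_v$ involves at most one block. So $\prod_v\phi_v$ is proportional to a product of probability densities $p_K^\eta$, one for each block. For $\eta=0$ these are the centered Gaussian conditional densities of the linear model.

The matrix $J$ is block triangular with respect to the strong components, so $\det(I-J)=\prod_S\det(I-J_S)$. Only the factors for $S_1,\dots,S_n$ depend on $\xi$.

Fix $i$ and drop it from the notation for the two edges. Let $B=(b_{vw})$ be the coefficient matrix on $S_i$, and put $d=\det(I-B)>0$ and $R=(I-B)^{-1}$. All entries of $R$ are positive, since $S_i$ is strongly connected and the coefficients are positive.

Write $s=\sin\xi_{u'_{i-1}}$ and $s'=\sin\xi_{u_i}$. By (8), at $\xi_Z=0$ the matrix $J_{S_i}$ is $B$ with $\eta s$ added in position $(v,w)$ and $\eta s'$ added in position $(v',w')$. The matrix determinant lemma gives
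$$\det(I-J_{S_i})=d\bigl[(1-\eta sR_{wv})(1-\eta s'R_{w'v'})-\eta^2ss'R_{wv'}R_{w'v}\bigr].$$
This equals $e_{u'_{i-1}}^{\mathsf T}L_i\,e_{u_i}$ for a constant $2\times2$ matrix $L_i$ with
$$\det L_i=-d^2\eta^2R_{wv'}R_{w'v}.$$

Integrating block by block, we find that $\Gamma$ is a positive multiple of
$$M_0L_1M_1\cdots L_nM_n,\qquad M_i=\int e_{u_i}e_{u_i'}^{\mathsf T}\,p^\eta_{K_i}\,d\xi_{K_i}.$$
The determinant of $M_i$ is the covariance of $\sin\xi_{u_i}$ and $\sin\xi_{u_i'}$ under $p^\eta_{K_i}$. It is continuous in $\eta$. At $\eta=0$ it equals
$$\exp\bigl(-(\lambda_i+\lambda_i')/2\bigr)\sinh\kappa_i\ne0,$$
where $\lambda_i,\lambda_i'$ are the two conditional variances. Hence, for small $\eta>0$, the parameter lies in $\Omega$ and all matrices in the product are invertible. So $\det\Gamma\ne0$. $\square$
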